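\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\add}{\mathrel{{+}{=}}}
\newcommand{\inputsize}{\mathcal L}
\title{A Sharp Complexity Threshold for First-Price Auctions:\\ Two Bidders Versus Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of Bayes--Nash equilibrium in first-price
auctions for every fixed number of bidders. Values are independent and
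have commonly known piecewise constant densities, the finite bid set is
part of the input, and ties are broken uniformly. With two bidders, an
$\varepsilon$-equilibrium can be found in time polynomial in the input
length and $\log(1/\varepsilon)$. With three bidders the same problem is
PPAD-complete. High precision is necessary for this hardness, since every
fixed number of bidders admits a fully polynomial-time approximation
scheme.

The two-bidder algorithm also allows atoms in the priors, and it returns
an exact mixed equilibrium when both supports are finite. It carries an
ordered curve of partial solutions from the highest bid to the lowest.
A third bidder can break this order. The sequence of bids then works as a
relay chain that runs a program on four real registers.
\end{abstract}

\section{Introduction}

In a first-price auction, each bidder learns its value for an item and
submits a sealed bid. The highest bidder wins and pays that bid. How far a
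bidder should stay below its value depends on the bids it expects from the
others. When bidders have different priors there is generally no formula
for the equilibrium, even with two bidders.

Filos-Ratsikas, Giannakopoulos, Hollender, Lazos, and
Po\c{c}as~\cite{FGHLP23} studied the complexity of this problem for
continuous values and finitely many bids. They proved $\PPAD$-completeness
when many bidders hold subjective beliefs about one another, and they posed
the case of a common prior as a central open problem. They also gave a
high-precision algorithm for a constant number of bidders and a constant
number of bids.

The classical auction has a few bidders and many possible bids, and it
falls outside both results. This leaves two questions. Can any fixed
number of independent bidders make the problem hard? And can one at least
solve the auction with two bidders? The usual reductions spend a bidder on
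each variable of a circuit, so they cannot address the first question. The
algorithm of~\cite{FGHLP23} solves polynomial systems whose dimension
grows with the bid set, so it does not answer the second.

We answer both. Two bidders are tractable at every precision, and three
bidders are hard. The two results come from the same recurrence, which
relates the bid distributions at consecutive bids. It preserves an order
when there are two bidders and can simulate a program when there are three.

\subsection{Classification by the number of bidders}

An $\varepsilon$-equilibrium is a profile of monotone strategies without
overbidding at which no bidder can gain more than $\varepsilon$ in
expectation. We write $\inputsize$ for the length of the description of
the priors and the bid set.

\begin{theorem}[Classification]\label{thm:main}
Fix the number $n$ of bidders. For independent values with piecewise
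constant densities and uniform tie-breaking, the complexity of finding an
$\varepsilon$-equilibrium is given by Table~\ref{tab:main}.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{@{}lcc@{}}
\toprule
Encoding of $1/\varepsilon$ & $n=2$ & fixed $n\geq3$\\
\midrule
Unary & P & P\\
Binary & P & $\PPAD$-complete\\
\bottomrule
\end{tabular}
\caption{The bid set is part of the input. P denotes deterministic time
$\poly(\inputsize,1/\varepsilon)$ in the first row and
$\poly(\inputsize,\log(1/\varepsilon))$ in the second.}
\label{tab:main}
\end{table}

The hardness proof adapts the relay chains that Hajiaghayi and
Mahdavi~\cite{HM26} built for network Cournot competition. Their firms
interact only through common prices. Signals are small changes from a
baseline, unequal market shares make the interaction asymmetric, and a
chain amplifies the desired influence until the others are negligible.
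Bidders likewise interact only through a common quantity, the highest bid.
In Section~\ref{sec:hardness} we lay a chain along the bid set and use the
same three bidders in every layer. A bidder with a large share of one bid
amplifies one component of the signal. The third bidder lets us choose
which component.

\subsection{Two bidders}

For two bidders we can allow more general priors and, for finite supports,
remove the error altogether.

\begin{theorem}[Two bidders]\label{thm:two}
Suppose that $n=2$ and that each prior consists of finitely many atoms and
a piecewise constant density. An $\varepsilon$-equilibrium can be computed
deterministically in $\poly(\inputsize,\log(1/\varepsilon))$ time. If both
supports are finite, an exact mixed equilibrium can be computed in
$\poly(\inputsize)$ time.
\end{theorem}

In Section~\ref{sec:two} we solve the indifference conditions downward
from the highest bid. Bidders may skip bids, so a partial solution can have
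no continuation or a continuum of them. We therefore follow a whole curve
of partial solutions and reparametrize it at each bid. Every coordinate
stays monotone along the curve, which reduces the search to bisection.

\subsection{Related work}

\paragraph{Complexity of first-price auctions.}
Athey~\cite{Athey01} proved that monotone pure equilibria exist for
continuous values and finite bid sets. Chen and Peng~\cite{CP23} prove
$\PPAD$-hardness for many independent bidders under a tie-breaking rule
supplied with the input. For uniform ties they give an approximation scheme
that runs in polynomial time for each fixed $\varepsilon$. Like them, we
encode variables in cutoffs and linearize the winning probabilities. With
discrete values, mixed equilibria are $\PPAD$-complete for subjective
priors~\cite{FGHK24} and for correlated priors~\cite{CCCPS26}. None of
these reductions covers independent common priors with uniform ties.
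Filos-Ratsikas et al.~\cite{FGHK26} give efficient algorithms for
identically distributed values, along with the first hardness result for
independent values and uniform ties. Our results concern bidders with
different priors. For a fixed number of such bidders and an unrestricted
finite bid set, we know of no earlier high-precision algorithm or
$\PPAD$-hardness proof.

\paragraph{Shooting and dynamic programming.}
Backward shooting is a standard numerical method for continuous
bids~\cite{MMRS94}. Wang, Shen, and Zuo~\cite{WSZ20} give an algorithm of
this kind for discrete values, continuous bids, and a different
tie-breaking rule. For discrete values and bids, Escamocher et
al.~\cite{EMS09} treat two bidders with a common two-point distribution.
Our approximation scheme applies the dynamic programming method of Kearns,
Littman, and Singh~\cite{KLS01} to the sequence of bids.

\paragraph{Relay chains and narrow circuits.}
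From~\cite{HM26} we take amplification by unequal shares, the two-stage
reduction through an auxiliary relay game, and the use of diagonal weights
to control approximate equilibria of that game. Their reduction gives each
interaction its own chain of new firms. We have room for only one chain,
which must carry the entire computation. For this we use the planar Brouwer
problem of Chen and Deng~\cite{CD09}, sampling at nearby
points~\cite{DGP09,CDT09,Mehta18}, the packing of many bits into one number
as in Deligkas, Fearnley, and Savani~\cite{DFS20}, and Bennett's
uncomputation~\cite{Bennett73}.

\section{Model and equilibrium approximation}\label{sec:model}

There are $n$ bidders and bids $0=b_0<b_1<\dots<b_m\leq1$, with $m\geq1$.
Bidder $i$ draws an independent uniform quantile $u\in(0,1]$ and has value
$q_i(u)\in[0,1]$, where $q_i$ is the nondecreasing quantile function of its
prior. Put $q_i(u)=0$ for $u\leq0$. All input numbers are rationals written
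in binary.

A strategy is a list of cutoffs $0=G_i(-1)\leq G_i(0)\leq\dots\leq
G_i(m)=1$. The bidder bids $b_j$ when $G_i(j-1)<u\leq G_i(j)$. As
in~\cite{FGHLP23,CP23}, no bid may exceed the bidder's value. For an
atomless prior this is a monotone pure strategy. At an atom it may
randomize. Breaking ties by independent uniform priorities shows that bid
$b_j$ wins for bidder $i$ with probability
\begin{equation}\label{eq:win}
 H_i(j)=\int_0^1\prod_{k\ne i}\bigl((1-t)G_k(j-1)+tG_k(j)\bigr)\,dt.
\end{equation}
If $j(u)$ indexes the bid made at quantile $u$, the bidder's regret is
\[
 \Reg_i=\int_0^1\Bigl(\max_l\,(q_i(u)-b_l)H_i(l)
                  -(q_i(u)-b_{j(u)})H_i(j(u))\Bigr)du.
\]
An $\varepsilon$-equilibrium has $\Reg_i\leq\varepsilon$ for all $i$, where
$0<\varepsilon\leq1$. One may instead require the bound separately at each
value. For continuous priors, an $\varepsilon$-equilibrium converts in
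polynomial time to such a profile with error
$(2n+10)\sqrt\varepsilon$~\cite[Section~2]{CP23}, so
Table~\ref{tab:main} holds under either definition. For piecewise constant
densities and $\varepsilon$ in binary, even the stronger version lies in
$\PPAD$~\cite{FGHLP23}.

We use three consequences of~\eqref{eq:win}. First, moving every cutoff by
at most $\zeta$ changes each $H_i(j)$ by at most $(n-1)\zeta$. Second,
$H_i$ is nondecreasing, so the gain from raising one's bid is nondecreasing
in one's value. This is \emph{single crossing}. Third, that gain is
$1$-Lipschitz in the value. Hence a profile without overbidding for
quantile functions $\tilde q_i\leq q_i$ has none for $q_i$, and passing
from $\tilde q_i$ to $q_i$ adds at most $\int_0^1(q_i-\tilde q_i)$ to the
regret.

\section{An approximation scheme for a fixed number of bidders}
\label{sec:fptas}

The winning probability of a bid depends on only two vectors of cutoffs.
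This suggests choosing the cutoffs from a grid, one bid at a time. A bidder
can deviate to a distant bid, but single crossing splits such a deviation
into short ones, which can be tested locally.

\begin{proposition}[Inverse-polynomial accuracy]\label{prop:fptas}
For fixed $n$, an $\varepsilon$-equilibrium can be computed in
$\poly(\inputsize,1/\varepsilon)$ time.
\end{proposition}
\begin{proof}
Let $1/\eta=\lceil(2nm+1)/\varepsilon\rceil$. Give the whole cell
$(c\eta,(c+1)\eta]$ of quantiles the value $q_i(c\eta)$. Restoring the true
values will cost at most $\eta$. By Nash's theorem, the game in which each
cell chooses a bid at most its value has a mixed equilibrium. Sort each
bidder's bids by quantile. This keeps the bid distributions, creates no
overbidding, and by single crossing does not lower expected utility. The
sorted profile is therefore an equilibrium. Now give each cell the bid of
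its top quantile. No cutoff moves by more than $\eta$, so every cell has
regret at most $2n\eta$.

Call a grid profile \emph{locally stable} if it has no overbidding and no
cell gains more than $2n\eta$ by a deviation that passes over no bid used
by its own bidder. We have shown that one exists. In a locally stable
profile, split an upward deviation at the used bids that it passes. Each
piece is tested for a cell of at least the deviator's value, so by single
crossing the total gain is at most $2nm\eta$. Downward deviations are
symmetric. Such a profile is thus an $\varepsilon$-equilibrium.

To find one, call $(j,G(j-1),G(j))$ the record of bid $j$. A node in layer
$j$ consists of this record and, for each bidder, the records of its
nearest used bids below and above $j$, if any. There are
$(m/\eta)^{O(n^2)}$ nodes. A node determines all local tests for deviations
to $b_j$ and the overbidding test at $b_j$. Consistency of the records is a
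condition on consecutive layers. Locally stable profiles correspond to
paths through this layered graph, and we find one by graph search.
\end{proof}

\section{PPAD-hardness for three bidders}\label{sec:hardness}

Suppose that a bidder is indifferent between $b_j$ and $b_{j+1}$. This ties
together its rivals' cutoffs at $j+1$, $j$, and $j-1$, so a small change at
the higher bids propagates to the lower ones. If two bidders are
indifferent at each step, four real numbers travel down the bid set. The
shape of a prior adds a monotone function of one combination of these
numbers to another. We use amplification to make each such operation read a
single register and write a single register.

\begin{theorem}[Three-bidder hardness]\label{thm:hard}
For every fixed $n\geq3$, finding an $\varepsilon$-equilibrium with
$\varepsilon$ given in binary is $\PPAD$-hard for independent priors with
piecewise constant densities.
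\end{theorem}

We first express a Brouwer problem as a program on four registers. We then
simulate the program in an auxiliary relay game, and finally realize that
game as an auction. All norms are maximum norms.

\subsection{Planar Brouwer instances as four-register programs}

The source problem is given by a Boolean circuit that colors
$\{0,\dots,2^d-1\}^2$ with colors $1,2,3$. Points with first coordinate
zero have color $1$, the other points with second coordinate zero have
color $2$, and the remaining boundary points have color $3$. Finding a unit
square whose corners show all three colors is $\PPAD$-hard~\cite{CD09}.

A \emph{ramp} is a continuous function that is affine on a bounded interval
and constant on each side of it. A program has real registers
$z_1,z_2,o_1,o_2$ and a list of instructions $r\add f(r')$, where $r\ne r'$
and $f$ is a ramp with rational data. The instruction $r\add-f(r')$ is its
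exact inverse. An instruction is \emph{primitive} if
$\{r,r'\}=\{z_1,z_2\}$, or if $\{r,r'\}=\{z_c,o_c\}$ for some $c$ and $f$
is nondecreasing. A program \emph{accepts} $z\in\R^2$ if its run from
$o=z$ ends with
\begin{equation}\label{eq:accept}
 |o_1+z_2|\leq1,\qquad |o_2-z_1|\leq1.
\end{equation}
Put $N=\left(\begin{smallmatrix}-1&-1\\1&-1\end{smallmatrix}\right)$, so
that $\|N^{-1}\|=1$. At the start of the run, the two expressions
in~\eqref{eq:accept} form the vector $-Nz$. Therefore
\begin{equation}\label{eq:apriori}
 \|z\|\leq1+2\Delta
 \quad\text{if some state within $\Delta$ of the initial one
 satisfies~\eqref{eq:accept}.}
\end{equation}

\begin{lemma}[Four registers suffice]\label{lem:program}
From a coloring circuit one can construct in polynomial time a program of
primitive instructions such that every accepted rational $z$ yields a
trichromatic square in polynomial time.
\end{lemma}
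\begin{proof}
We first write a program of \emph{cross} instructions, which involve one
$z$-register, one $o$-register, and any ramp. Let $\omega=2^{-d}/128$, and
consider the samples $z+4\omega s(1,1)$ for $s=0,\dots,31$. A sample is
\emph{good} if both coordinates are at distance at least $\omega$ from all
multiples of $2^{-d}$. At most one sample fails in each coordinate, so at
least $30$ are good. Assign to a good sample the grid point obtained by
replacing each coordinate $t$ by $\lfloor2^dt\rfloor$, clipped to
$[0,2^d-1]$. These grid points are corners of a single unit square.

\emph{Evaluating one sample.}
Let $\chi$ be the ramp that rises from $0$ at $-\omega$ to $1$ at $\omega$,
and let $U=2000$. A register \emph{holds} the integer $a$ if it is within
$U/4$ of $Ua$. For such a register, $[r\geq k]:=\chi(r-U(k-\frac12))$
evaluates the test $a\geq k$ exactly. The following block, for sample $s$,
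uses $h=o_1$ as a stack of bits and writes to $o_2$. Its description
assumes that the sample is good and that all registers start in
$[-300,300]$.
\begin{enumerate}[itemsep=2pt]
\item For $c=1,2$ and $b=1,\dots,d$, with $k$ bits already stored, execute
\[
 h\add U2^k\chi(z_c+4\omega s-2^{-b}),\qquad
 z_c\add-2^{-b}[h\geq2^k].
\]
This greedy binary expansion stores the bits of the grid point in $h$.
Each $z_c$ moves by less than one and so holds zero.
\item Evaluate the circuit, written with NAND gates, pushing each wire onto
$h$. The top bit of $h$, in position $k$, moves to the next free position
$k'$ of $z_1$ by
\[
 z_1\add U2^{k'}[h\geq2^k],\qquad h\add-U2^k[z_1\geq2^{k'}].
\]
To add any stored bit to $z_2$, or subtract it, move the bits above it to
$z_1$, execute $z_2\add\pm U[h\geq2^k]$ for its position $k$, and invert
the moves. For a gate, add its two inputs to $z_2$, push $1-[z_2\geq2]$
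onto $h$, and subtract the inputs.
\item Let $v_1=(1,0)$, $v_2=(0,1)$, and $v_3=(-1,-1)$. For each color $c$,
add its indicator wire to $z_2$, execute $o_2\add(Nv_c)_2[z_2\geq1]$, and
subtract the wire.
\item Invert, in reverse order, all preceding instructions of the block
except the three that write to $o_2$.
\end{enumerate}
No instruction of the block reads $o_2$. Hence on \emph{every} input the
block restores $z$ and $o_1$ exactly. A second block swaps the roles of
$o_1$ and $o_2$ and writes $(Nv_c)_1$. The vectors $Nv_c$ are $(-1,1)$,
$(-1,-1)$, and $(2,0)$, so each block changes its target by at most four.
The program runs both blocks for each of the $32$ samples.

\emph{Decoding.}
The program maps $(z,z)$ to $(z,z+F)$ with $\|F\|\leq128$, and it accepts
when $\|F-Nz\|\leq1$. In that case $\|z\|\leq129$, and every block starts
with registers in $[-257,257]$. Let $n_c$ count the good samples of color
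$c$. The bad samples contribute at most eight to each coordinate of $F$, so
\[
 \|z-(n_1-n_3,\ n_2-n_3)\|\leq9.
\]
Let $c\in\{1,2\}$. If $n_c-n_3\geq10$, then $z_c\geq1$, and the boundary
coloring gives $n_c=0$. If $n_3-n_c\geq10$, then $z_c\leq-1$, and it gives
$n_3=0$. Both are contradictions, so $|n_c-n_3|\leq9$. A missing color
would leave at most $0+9+18<30$ good samples. Thus all three colors occur.

\emph{Primitive instructions.}
Let $S\geq1$ bound the sum of $\sup|f|$ over this program. Let $\psi$ be
the identity clipped to $[-2^{13}S,2^{13}S]$. The primitive instructions
\[
 z_1\add-\psi(z_2),\qquad z_2\add\psi(z_1),\qquad z_1\add-\psi(z_2)
\]
rotate $z$ by a quarter turn whenever $\|z\|\leq2^{12}S$. For a cross
instruction on $z_b$ and $o_c$, at most three turns bring $z_b$ or $-z_b$,
as we choose, into position $c$. One of the two signs makes the ramp
nondecreasing. Apply the turns, the resulting primitive instruction, and
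the exact inverse of the turns. That inverse is $2^9$-Lipschitz, so this
replacement moves any state by at most $2^9\sup|f|$, whether or not
clipping occurs. By~\eqref{eq:apriori}, an accepted run has norm at most
$2^{11}S$ between replacements. All its turns are therefore exact, and it
agrees with the run of the first program.
\end{proof}

\subsection{The relay game}

A \emph{relay chain} has layers $0,\dots,\ell+1$. In each layer two of the
bidders $1,2,3$ are \emph{active}. The signal $x_j\in\R^3$ of layer $j$
vanishes in the inactive coordinate. A layer is \emph{standard} if bidders
$1$ and $2$ are active, and both end layers are standard. The chain has
rational gains $\rho_{kj}\geq1$ for $1\leq j\leq\ell+1$. We allow
$\rho_{kj}>1$ only if $k\ne3$ and layers $j-1$ and $j$ are standard. For
$1\leq j\leq\ell$, each active bidder $i$ has a nondecreasing continuous
piecewise affine function $\varphi_{ij}$. Define
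\begin{equation}\label{eq:relay}
 w_{ij}=\sum_{k\ne i}\frac{x_{k,j-1}+\rho_{kj}x_{kj}}{1+\rho_{kj}},
 \qquad e_{ij}=w_{ij}-w_{i,j+1}-\varphi_{ij}(x_{ij}).
\end{equation}
In the auction, $x_{ij}$ will be the relative change in $G_i(j)$, $w_{ij}$
the relative change in $H_i(j)$, and $e_{ij}$ the incentive to increase
$x_{ij}$. Given ranges $R_j\geq2$ and a tolerance $0<\xi\leq1$, a
\emph{relay equilibrium} has $x_0=x_{\ell+1}=0$ and, for $1\leq j\leq\ell$
and active $i$,
\begin{equation}\label{eq:relay-eq}
 |x_{ij}|\leq R_j,\qquad
 e_{ij}>\xi\Rightarrow x_{ij}\geq R_j-1,\qquad
 e_{ij}<-\xi\Rightarrow x_{ij}\leq1-R_j.
\end{equation}

When convenient we identify $x_j$ and $e_j$ with their two active
coordinates. Let $A_j$ be the $2\times2$ coefficient matrix of $x_{j-1}$ in
$e_j$. Up to ordering and positive column scaling, it is
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ or
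$\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$, so it is
invertible. A \emph{trajectory} is a sequence with $x_{\ell+1}=0$ and
$e_1=\dots=e_\ell=0$. It is determined by $x_\ell$, and its last signal
$x_0$ need not vanish.

We build the chain downward from layer $\ell$. The \emph{state} of a
trajectory at a standard layer $j\leq\ell$ is $(p,a)\in\R^2\times\R^2$,
where
\[
 p_k=w_{i,j+1},\qquad a_k=x_{kj}-p_k\qquad(\{i,k\}=\{1,2\}).
\]
An \emph{ordinary step} passes from a standard layer $j$ to a standard
layer $j-1$. An \emph{exchange} passes from a standard layer $j$ to a
standard layer $j-3$, with bidder $2$ inactive in layer $j-1$ and bidder
$1$ inactive in layer $j-2$. In an exchange, the gains with indices
$j,j-1,j-2$ are one and the functions $\varphi$ of those layers are zero.

\begin{lemma}[Transfer rules]\label{lem:transfer}
An ordinary step maps the state to
\begin{equation}\label{eq:step}
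 p_k'=p_k+f_k,\qquad a_k'=-\rho_{kj}(a_k-f_k),
 \qquad\text{where } f_k=\varphi_{ij}(p_i+a_i).
\end{equation}
An exchange maps $(p_1,a_1,p_2,a_2)$ to $(-a_1,p_1,a_2,-p_2)$.
\end{lemma}
\begin{proof}
In an ordinary step, $e_{ij}=0$ gives $p'_k=w_{ij}=p_k+f_k$. The definition
of $w_{ij}$ then gives $x_{k,j-1}=p'_k-\rho_{kj}(x_{kj}-p'_k)$. For an
exchange put $u=p+a$ and $y=p-a$. Solving $e_j=e_{j-1}=e_{j-2}=0$ in turn
gives
\begin{equation}\label{eq:exchange}
\begin{aligned}
 x_j&=(u_1,u_2,0),& x_{j-1}&=(y_1-y_2,0,y_2),\\
 x_{j-2}&=(0,u_1+u_2,-u_1),& x_{j-3}&=(y_1,-y_2,0).
\end{aligned}
\end{equation}
Thus $p'_1=(y_1-u_1)/2=-a_1$ and $p'_2=(u_2-y_2)/2=a_2$. Subtracting these
from $x_{j-3}$ gives $a'=(p_1,-p_2)$.
\end{proof}

Our chains start with $\rho_{k,\ell+1}=1$ and a \emph{top step}, which is
an ordinary step from layer $\ell$ with unit gains and
$\varphi_{i\ell}(x)=x/2$. It produces
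\begin{equation}\label{eq:top}
 p_1=p_2=\frac{x_{1\ell}+x_{2\ell}}2,\qquad
 a_2=-a_1=\frac{x_{1\ell}-x_{2\ell}}2.
\end{equation}
A chain is \emph{regular} if the rest of it consists of exchanges and of
ordinary steps with bounded functions $\varphi$. Name the registers
\[
 (z_1,z_2,o_1,o_2)=(p_1,a_2,p_2,-a_1).
\]
Then~\eqref{eq:top} says that $o=z$. At layer zero we have
$x_0=(z_1-o_2,\ o_1+z_2)$, which is the quantity tested
in~\eqref{eq:accept}.

\begin{lemma}[Amplification isolates an instruction]\label{lem:amplify}
From a program of primitive instructions one can construct in polynomial
time a regular chain with the following property. If a trajectory has
$\|x_0\|\leq1/2$, then the program accepts the vector $z$ given
by~\eqref{eq:top}.
\end{lemma}
\begin{proof}
An \emph{idle} step, with unit gains and $\varphi=0$, negates $a$. A step
with $\varphi=0$ followed by an idle step multiplies each $a_k$ by any
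chosen factor at least one. Preceding these two steps by one exchange and
following them by three multiplies $p_k$ instead. So a constant number of
layers applies any diagonal matrix with entries at least one.

Now take a step with unit gains in which bidder $i$ has a nondecreasing
ramp $f$ and the other function is zero. Placing an idle step after it or
before it gives, for $s=1$ or $s=-1$ respectively, the map
\[
 K:\quad (p_k,a_k)\add f(p_i+sa_i)\,(1,-s).
\]
Choose one of $p_i,a_i$ to be read and one of $p_k,a_k$ to be written. Let
$D$ be diagonal, with entry one on these two coordinates, $\gamma$ on the
other coordinate of bidder $i$, and $1/\gamma$ on the other coordinate of
bidder $k$. In $D^{-1}KD$ both unwanted terms carry a factor $\gamma$.
Dropping them leaves
\[
 p_k\add f(p_i),\qquad a_k\add-sf(p_i),\qquad
 p_k\add f(sa_i),\qquad\text{or}\qquad a_k\add-sf(sa_i).
\]
The middle two forms give ramps of either direction between $z_1=p_1$ and
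$z_2=a_2$. The first gives the nondecreasing ramps between $z_1$ and $o_1$,
and the last gives those between $z_2$ and $o_2=-a_1$. These are all the
primitive instructions.

Suppose that the state of the chain is $\sigma$ times the simulated state,
where initially $\sigma=1$. Apply $\gamma^{-1}D$, then $K$ with the ramp
$(\sigma/\gamma)f(\gamma x/\sigma)$, and then $\gamma^{-1}D^{-1}$. Both
matrices have entries at least one when $\gamma\leq1$. This applies
$D^{-1}KD$ to the simulated state and replaces $\sigma$ by
$\sigma/\gamma^2$.

Let the program have $P$ instructions, and let $S\geq1$ bound the absolute
values and slopes of its ramps. Since $\sigma\geq1$, the final simulated
state satisfies~\eqref{eq:accept} with $1/2$ in place of $1$. Each
simulated instruction moves the state by at most $S$, so
by~\eqref{eq:apriori} all simulated states have norm at most $4PS$. This
bound does not depend on $\gamma$. Each instruction is thus executed with
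error at most $4\gamma PS^2$, and each exact instruction is
$(1+S)$-Lipschitz. Choose $\gamma$ with $4\gamma P^2S^2(1+S)^P=1/4$. The
exact run ends within $1/4$ of the simulated one, and so it accepts. All
gains and ramps have polynomial encoding length.
\end{proof}

\subsection{Interiority of relay equilibria}

A relay equilibrium follows a trajectory only if no signal is held at the
end of its range. To exclude this, we eliminate the layers from the top. We
show that the layers above $j$, taken together, push $x_j$ back toward
zero. A range much wider than that of layer $j-1$ is then never reached.

\begin{lemma}[Relays stay interior]\label{lem:interior}
For a regular chain one can compute ranges $R_j$ and a tolerance $\xi$ in
polynomial time such that, for every relay equilibrium, the trajectory with
the same $x_\ell$ has $\|x_0\|\leq1/2$.
\end{lemma}
\begin{proof}
Delete the bounded functions $\varphi$, keeping the top step. The
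trajectories of this linear chain have the form $x_j=T_jx_\ell$. We claim
that for $1\leq j\leq\ell$ there is a positive diagonal matrix $W_j$ with
\begin{equation}\label{eq:positive}
 x_j^\top W_jA_jx_{j-1}>0
 \quad\text{on every nonzero linear trajectory.}
\end{equation}
At the top step $A_\ell x_{\ell-1}=x_\ell/2$, so take $W_\ell=I$. At every
lower standard layer, the state is a nonzero point of a plane
\[
 p_2=\kappa p_1,\qquad a_2=-\kappa'a_1,\qquad\kappa,\kappa'>0,
\]
that depends only on the layer. Indeed, \eqref{eq:top} has
$\kappa=\kappa'=1$, a linear ordinary step multiplies $\kappa'$ by
$\rho_{2j}/\rho_{1j}$, and an exchange swaps $\kappa$ and $\kappa'$. In an
ordinary step, the two summands of~\eqref{eq:positive} are positive
multiples of
\begin{align*}
 x_{1j}x_{2,j-1}&=\kappa p_1^2+\rho_{2j}\kappa'a_1^2
                   +(\kappa+\rho_{2j}\kappa')p_1a_1,\\
 x_{2j}x_{1,j-1}&=\kappa p_1^2+\rho_{1j}\kappa'a_1^2
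                   -(\rho_{1j}\kappa+\kappa')p_1a_1.
\end{align*}
Choose the weights to cancel $p_1a_1$. In the three layers of an exchange
take $W=I$. By~\eqref{eq:exchange}, each of the three expressions equals
$(u_1y_2+u_2y_1)/2=\kappa p_1^2+\kappa'a_1^2$. This proves the claim. It
follows that $T_j$ is invertible and that $Z_j=A_jT_{j-1}T_j^{-1}$
satisfies $x^\top W_jZ_jx>0$ for $x\ne0$. These matrices have rational
entries of polynomial length, so this quadratic form is at least
$2^{-\poly}\|x\|^2$.

Now take a relay equilibrium, and suppose that $\|e_l\|\leq\xi$ for all
$l>j$. Call a vector \emph{bounded} if its norm is at most a number
$2^{\poly}$ computable from the chain alone, independently of the ranges
and of $\xi$. Solving the equations of the layers above $j$ shows that
$x_l-T_lx_\ell$ is bounded for $l\geq j$. Substituting into $e_j$ shows
that
\[
 e_j-A_jx_{j-1}+Z_jx_j
\]
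is bounded. By~\eqref{eq:relay-eq}, $x_{ij}e_{ij}\geq-|x_{ij}|$ for both
active bidders. Summing with the weights $W_j$ gives
$\|x_j\|\leq\Lambda(1+\|x_{j-1}\|)$ for one computable
$\Lambda=2^{\poly}$. Set $R_0=0$ and $R_j=\Lambda(1+R_{j-1})+2$. Then
$\|x_j\|\leq R_j-2$, and~\eqref{eq:relay-eq} gives $\|e_j\|\leq\xi$. By
downward induction this holds in every layer.

The recurrence that determines $x_{j-1}$ is $2^{\poly}$-Lipschitz. Hence
the equilibrium is within $2^{\poly}\xi$ of the trajectory with the same
$x_\ell$. The equilibrium has $x_0=0$, so $\xi=2^{-\poly}$ suffices.
\end{proof}

\subsection{Auction construction and regret transfer}

We realize a gain $\rho_{kj}$ by letting bidder $k$'s cumulative bid
probability grow by that factor at $b_j$. Each signal lives in a narrow
block of quantiles whose values are nearly indifferent between two
consecutive bids. Between these blocks we place anchors. The bids grow so
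quickly that an anchor cannot afford the next bid and finds its own bid
very cheap.

\begin{lemma}[Realizing a chain]\label{lem:auction}
Fix $n\geq3$. Given a relay chain, ranges, and a tolerance, one can
construct in polynomial time an $n$-bidder auction with piecewise constant
densities and a rational $\varepsilon>0$ such that every
$\varepsilon$-equilibrium yields a relay equilibrium in polynomial time.
\end{lemma}
\begin{proof}
We use a small parameter $\mu>0$. The constants in $O(\cdot)$ and
$\Omega(\cdot)$ are independent of $\mu$ and lie between $2^{-\poly}$ and
$2^{\poly}$, for a fixed polynomial in the length of the given data. Thus
some $\mu$ of polynomial encoding length satisfies all the comparisons
below.

\emph{Baseline.}
Put $b_0=0$ and $b_j=\mu^{3(\ell+2-j)}$ for $1\leq j\leq\ell+2$. The bids
are $b_0,\dots,b_{\ell+1}$, and $\varepsilon=b_1\mu^6$. Bidders beyond the
third have values uniform on $[b_1/4,b_1/2]$. They must bid zero and do not
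affect the winning probability of a positive bid. For $k\leq3$ put
\[
 g_{k,\ell+1}=1,\qquad g_{k,j-1}=g_{kj}/\rho_{kj},\qquad
 \bar G_k(j)=g_{kj}\bigl(1-(\ell+1-j)\mu\bigr).
\]
Let $\bar H_i$ be the winning probabilities at these cutoffs, and put
$r_{ij}=\bar H_i(j)/\bar H_i(j+1)$ for $1\leq j\leq\ell$. Since
$\bar G_k(j+1)\geq(1+\mu)\bar G_k(j)$, we have
$\Omega(1)\leq r_{ij}\leq(1+\mu)^{-2}\leq1-\mu$.

\emph{Priors.}
If $i$ is active in layer $j$ and $1\leq j\leq\ell$, its signal block
$I_{ij}$ consists of the quantiles $\bar G_i(j)(1+\mu^2x)$ with
$|x|\leq R_j$. Otherwise $I_{ij}=\{\bar G_i(j)\}$. Anchor $0$ is the
interval below $I_{i0}$, and anchor $j$ is the interval between $I_{i,j-1}$
and $I_{ij}$. Each anchor has length $\Omega(\mu)$. On anchor $j$ the value
increases affinely from $b_{j+1}/4$ to $b_{j+1}/2$. On a signal block, the
value at coordinate $x$ is
\[
 v(x)=b_j+\frac{b_{j+1}-b_j}{1-r_{ij}}\bigl(1+\nu(x)\bigr),\qquad
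 \nu(x)=\frac{\mu^2r_{ij}}{1-r_{ij}}\bigl(\varphi_{ij}(x)+\mu x\bigr).
\]
Here $\nu(x)=O(\mu)$, and so
\begin{equation}\label{eq:margin}
 \frac{v(x)-b_{j+1}}{v(x)-b_j}
 =r_{ij}+\frac{(1-r_{ij})\nu(x)}{1+\nu(x)}
 =r_{ij}\bigl(1+\mu^2\varphi_{ij}(x)+O(\mu^3)\bigr).
\end{equation}
In particular $b_{j+1}<v(x)\leq2b_{j+1}/\mu<b_{j+2}/4$. The quantile
function is strictly increasing and piecewise affine, so it defines a
piecewise constant density.

\emph{Anchors.}
Fix an $\varepsilon$-equilibrium. We claim that, for each bidder $i\leq3$
and each $j$, the quantiles in or above anchor $j$ that bid less than $b_j$
have measure at most $\mu^6$. This is trivial for $j=0$. Suppose it holds
for $j-1$. Anchor $j-1$ cannot bid more than $b_{j-1}$. So with probability
$\Omega(\mu)$, a given rival bids $b_{j-1}$ and all other rivals bid zero.
It follows that $H_i(j)-H_i(j-1)=\Omega(\mu)$. A value
$v\geq b_{j+1}/4=b_j/(4\mu^3)$ therefore gains at least
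$v\,\Omega(\mu)-b_j\geq b_1$ by moving from a lower bid to $b_j$. The
regret bound proves the claim.

Quantiles below $I_{ij}$ cannot bid more than $b_j$. With the claim, this
gives $\min I_{ij}\leq G_i(j)\leq\max I_{ij}+\mu^6$. Let $x_{ij}$ be the
coordinate of the point of $I_{ij}$ nearest to $G_i(j)$, and let it be zero
if the block is a single point. Then
$G_i(j)=\bar G_i(j)(1+\mu^2x_{ij})+O(\mu^6)$.

\emph{Incentives.}
If $i$ is active in layer $j-1$ or $j$, expansion of~\eqref{eq:win} gives
\begin{equation}\label{eq:linear}
 H_i(j)=\bar H_i(j)\bigl(1+\mu^2w_{ij}+O(\mu^3)\bigr).
\end{equation}
To check the coefficients, suppose first that all gains at $j$ are one.
Each baseline factor in~\eqref{eq:win} is then constant in $t$ up to
relative error $O(\mu)$, so both of its cutoffs have logarithmic derivative
$\frac12+O(\mu)$. Otherwise both layers are standard, so $i\ne3$ and bidder
$3$ has no signal. Its factor is $1+O(\mu)$. The two cutoffs of the
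remaining rival $k$ have logarithmic derivatives $1/(1+\rho_{kj})+O(\mu)$
and $\rho_{kj}/(1+\rho_{kj})+O(\mu)$. In both cases the quadratic remainder
is $O(\mu^4)$.

Let $i$ be active in layer $j$, where $1\leq j\leq\ell$, and let $x$ be a
coordinate of its block with $|x-x_{ij}|\leq\mu$.
By~\eqref{eq:margin} and~\eqref{eq:linear}, the utility of $b_j$ minus that
of $b_{j+1}$ at value $v(x)$ is
\[
 (v(x)-b_j)\,H_i(j+1)\,r_{ij}\,\mu^2\bigl(e_{ij}+O(\mu)\bigr).
\]
The factor in front of the last bracket is $\Omega(b_1\mu^2)$. Suppose that
$e_{ij}>\xi$ and $x_{ij}<R_j-1$. The quantiles with
$x_{ij}<x<x_{ij}+\mu$ have measure $\Omega(\mu^3)$ and bid $b_{j+1}$.
Moving them to $b_j$ gains $\Omega(b_1\mu^5)>\varepsilon$, a contradiction.
If $e_{ij}<-\xi$ and $x_{ij}>1-R_j$, use the quantiles with
$x_{ij}-\mu<x<x_{ij}$. All but measure $\mu^6$ of them bid $b_j$, and
moving them to $b_{j+1}$ gives the same contradiction. Thus $x$
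satisfies~\eqref{eq:relay-eq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemmas~\ref{lem:program}, \ref{lem:amplify}, \ref{lem:interior},
and~\ref{lem:auction} to a coloring circuit, in this order. An
$\varepsilon$-equilibrium of the resulting auction gives a relay
equilibrium. Its signal $x_\ell$ gives an accepted input
through~\eqref{eq:top}, and that input gives a trichromatic square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:fptas} gives the first row of the table.
Theorem~\ref{thm:hard} and the membership result of~\cite{FGHLP23} give
the complete entry. The remaining entry follows from
Theorem~\ref{thm:two}, which we prove next.
\end{proof}

\section{A shooting algorithm for two bidders}\label{sec:two}

Throughout this section $\{i,k\}=\{1,2\}$, so that
$2H_i(j)=G_k(j-1)+G_k(j)$. Suppose that the cutoffs are known down to index
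$j$. Indifference of bidder $i$ between $b_j$ and $b_{j+1}$ proposes a
candidate $C_k$ for $G_k(j-1)$. If both candidates are below the current
cutoffs, both bidders use $b_j$. If both are above, both skip it. If one
candidate equals its cutoff, that bidder skips $b_j$ and the other may put
additional probability on it. In the remaining cases the partial solution
cannot be continued. We join the possible continuations into a single
curve.

Write $\clip(x;\alpha,\beta)$ for the point of $[\alpha,\beta]$ nearest to
$x$, and set
\[
 \delta=\varepsilon/7,\qquad\lambda=\delta/4,\qquad T=2\lambda^{-m},
 \qquad B=T+m+1,\qquad\eta=\frac{\delta}{mB}.
\]
Replace $q_i$ by $\tilde q_i(u)=\delta^{-1}\int_{u-\delta}^uq_i$ for
$u\leq1$. This function is nondecreasing and $1/\delta$-Lipschitz. It
satisfies $\tilde q_i\leq q_i$ and $\int_0^1(q_i-\tilde q_i)\leq\delta$.
For $0\leq j<m$ put
\[
 r_j(v)=\max\Bigl\{\lambda,\frac{v-b_{j+1}}{v-b_j}\Bigr\}
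 \quad(v>b_{j+1}),\qquad r_j(v)=\lambda\quad(v\leq b_{j+1}).
\]
This ratio lies in $[\lambda,1]$, is nondecreasing, and is
$1/(b_{j+1}-b_j)$-Lipschitz.

\subsection{Ordered curves of partial solutions}

Fix $t\in[0,T]$. We define continuous curves $G^j,C^j,E^j:\R\to\R^2$,
starting from
\[
 G^m(\theta)=(1,1),\qquad C^m(\theta)=(t-\theta,\ t+\theta).
\]
For $j=m,\dots,0$, let $\theta_k$ be the root of $G^j_k-C^j_k$, which
Lemma~\ref{lem:order} shows to be unique. Let
$\alpha=\min\{\theta_1,\theta_2\}$ and $\beta=\max\{\theta_1,\theta_2\}$,
and put
\[
 \pi_j(\theta)=\clip\bigl(\theta_1;\ \theta_2-(\theta-\alpha)_+,\
                \theta_2+(\theta-\alpha)_+\bigr),\qquad
 f_1=(\alpha-\theta)_+,\quad f_2=(\theta-\beta)_+.
\]
Thus $\pi_j$ rests at $\theta_2$ for $\theta\leq\alpha$, travels to
$\theta_1$ at unit speed, and rests there for $\theta\geq\beta$. With $G^j$
and $C^j$ evaluated at $\pi_j(\theta)$, define
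\begin{equation}\label{eq:next}
 G_k^{j-1}(\theta)=\min\{G^j_k,C^j_k\}-f_k,\qquad
 E_k^{j-1}(\theta)=\max\{G^j_k,C^j_k\}+f_k.
\end{equation}
For $0\leq j<m$ the candidates are, with everything evaluated at $\theta$,
\begin{equation}\label{eq:candidate}
 C^j_k=r_j\bigl(\tilde q_i(G^j_i)\bigr)\,
        \clip(G^j_k+E^j_k;\,0,\,2T+2)-G^j_k+(-1)^k\eta\theta.
\end{equation}

\begin{lemma}[Order is preserved]\label{lem:order}
For $0\leq j\leq m$, the function $G^j_1-C^j_1$ increases and
$G^j_2-C^j_2$ decreases, each at rate at least $\eta$. For $-1\leq j<m$,
the functions $G^j_1,E^j_2$ are nondecreasing and $G^j_2,E^j_1$ are
nonincreasing. For these $j$, with $B_j=T+m-j\leq B$,
\begin{equation}\label{eq:size}
 G^j_1(\theta)\leq\min\{1,B_j+\theta\},\qquad
 G^j_2(\theta)\leq\min\{1,B_j-\theta\}.
\end{equation}
\end{lemma}
\begin{proof}
We use downward induction. The first assertion is clear for $j=m$. For
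$j<m$, the right side of~\eqref{eq:candidate} is nondecreasing in $G_i^j$
and $E_k^j$. It is nonincreasing in $G_k^j$ because $r_j\leq1$. Hence
$C^j_1$ decreases and $C^j_2$ increases at rate at least $\eta$, and the
first assertion follows.

Now consider~\eqref{eq:next}. Outside $[\alpha,\beta]$ only $f_1$ or $f_2$
varies, in the required direction. If $\theta_2\leq\theta_1$, then
$G^j\leq C^j$ between the roots and $\pi_j$ increases. The new pair
$(G^{j-1},E^{j-1})$ is then $(G^j,C^j)$. If $\theta_1<\theta_2$, then
$G^j\geq C^j$ between the roots and $\pi_j$ decreases. The new pair is
$(C^j,G^j)$ traversed backward. Both have the stated monotonicity.

The bound $G^{j-1}\leq1$ is immediate. If $\alpha\geq-B_j$, then
$G_1^{j-1}\leq1-f_1\leq B_{j-1}+\theta$. This covers $j=m$, where
$\alpha=-|t-1|$ and $B_m=T$. For $j<m$, evaluating~\eqref{eq:candidate} at
the root gives
$0\leq2G_1^j(\theta_1)+\eta\theta_1\leq2B_j+(2+\eta)\theta_1$, so
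$\theta_1\geq-B_j$. The only remaining case therefore has
$\theta_2<\theta_1$. There $\pi_j(\theta)-f_1\leq\theta$, and induction
gives $G_1^{j-1}\leq B_j+\theta$. The bound for bidder $2$ is symmetric.
\end{proof}

\subsection{Regret at the end of the curve}

A point on the last curve determines cutoffs at every bid, and $G^{-1}_k$
is the probability that bidder $k$ has left unassigned. We aim for a small
positive amount. It keeps all winning probabilities in the recurrence away
from zero, which rules out overbidding.

\begin{lemma}[Regret certificate]\label{lem:certificate}
Suppose that $\delta\leq G_k^{-1}(\theta)\leq3\delta$ for $k=1,2$. Put
$\theta^{(-1)}=\theta$ and $\theta^{(j)}=\pi_j(\theta^{(j-1)})$. Then the
cutoffs $G_k^j(\theta^{(j)})$ for $0\leq j\leq m$ form a
$6\delta$-equilibrium.
\end{lemma}
\begin{proof}
Write $g_k(j)=G_k^j(\theta^{(j)})$ for $j\geq-1$ and
$h_k(j)=g_k(j)+C_k^j(\theta^{(j)})$ for $j\geq0$. By~\eqref{eq:next},
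$g_k$ is nondecreasing in $j$, and
\begin{equation}\label{eq:virtual}
 h_k(j)=g_k(j-1)+E_k^{j-1}(\theta^{(j-1)})
       \geq g_k(j-1)+g_k(j)\geq2\delta.
\end{equation}
The first inequality is tight whenever $g_i(j-1)<g_i(j)$. Indeed, in that
case either $f_i>0$ or $C_i^j<G_i^j$ at $\theta^{(j)}$. If $f_i>0$, then
$\theta^{(j)}=\theta_k$ and $f_k=0$. If $C_i^j<G_i^j$, then
$C_k^j\leq G_k^j$, and $f_k=0$ because $\theta^{(j)}\ne\theta_i$. Either
way $E_k^{j-1}=g_k(j)$.

All $g_k(j)$ are positive, so~\eqref{eq:size} gives
$|\theta^{(j)}|\leq B$ for $j<m$. We also have $h_k(m)\leq2T+1$, and each
step down adds at most $\eta B=\delta/m$. The clipping
in~\eqref{eq:candidate} is thus inactive, and
\begin{equation}\label{eq:indifference}
 \bigl|h_k(l)-r_l\bigl(\tilde q_i(g_i(l))\bigr)h_k(l+1)\bigr|\leq\delta/m
 \qquad(0\leq l<m).
\end{equation}

Take a quantile $u\in(g_i(j-1),g_i(j)]$. Put $v=\tilde q_i(u)$ and
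$s_l=\prod_{l'<l}r_{l'}(v)\leq1$. We have $v\leq\tilde q_i(g_i(l))$ for
$l\geq j$, and the reverse inequality for $l<j$.
Telescoping~\eqref{eq:indifference} gives
\[
 s_lh_k(l)\leq s_jh_k(j)+\delta\qquad(0\leq l\leq m).
\]
Since $h_k(j)\leq2$ and $h_k(0)\geq2\delta$, the case $l=0$ gives
$s_j\geq\delta/2>\lambda$. So no factor of $s_j$ equals $\lambda$. It
follows that $v\geq b_j$ and $vs_j=v-b_j$. For every $l$ we have
$vs_l\geq(v-b_l)_+$.

In the actual profile the quantiles below $g_k(-1)$ bid zero.
By~\eqref{eq:virtual}, $2H_i(l)\leq h_k(l)$ for all $l$, and
$h_k(j)\leq2H_i(j)+3\delta$. Hence
\[
 (v-b_l)H_i(l)\leq\tfrac12vs_lh_k(l)\leq(v-b_j)H_i(j)+2\delta.
\]
The quantiles below $g_i(-1)$ add at most $3\delta$ to the regret, and
restoring $q_i$ adds at most $\delta$.
\end{proof}

By Lemma~\ref{lem:order}, $G_1^{-1}-G_2^{-1}$ is nondecreasing and runs
from $-\infty$ to $\infty$. Wherever it vanishes, both coordinates equal
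\[
 M(t)=\max_{\theta\in\R}\min\{G_1^{-1}(\theta),G_2^{-1}(\theta)\}.
\]
At every other $\theta$, the number $M(t)$ lies between the two
coordinates. It remains to find $t$ with $M(t)$ close to $2\delta$.

\begin{lemma}[Bracketing]\label{lem:bracket}
We have $M(0)\leq0$ and $M(T)=1$.
\end{lemma}
\begin{proof}
For $t=0$ the two coordinates of $C^m$ sum to zero. By~\eqref{eq:next},
those of $G^{-1}$ sum to at most zero. For $t=T$, we claim that at
$\theta=0$ every level $j\geq0$ has $G^j=(1,1)$ and
$\lambda^{m-j}(1+T)\leq G_k^j+C_k^j\leq1+T$. This is true for $j=m$. If it
holds at $j$, then $C_k^j(0)>1$, so $\theta_2<0<\theta_1$. Thus
$\pi_j(0)=0$ and $f_1=f_2=0$, and~\eqref{eq:next} gives
$G^{j-1}(0)=(1,1)$. For $j\geq1$, equation~\eqref{eq:candidate} gives the
bounds at $j-1$. Finally $G^{-1}(0)=(1,1)$.
\end{proof}

\subsection{Running time}

For each $t$ we compute and store the two roots of every level, from $j=m$
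down to $j=0$. Regard these roots as extra inputs. Each curve is then given
by a straight-line program of length $O(m)$. Its operations are affine
maps, maxima, minima, the functions $\tilde q_i$ and $r_j$, and the product
in~\eqref{eq:candidate}, whose factors are bounded. So it is
$\Lambda$-Lipschitz jointly in $t$, $\theta$, and the stored roots, with
$\log\Lambda=\poly(\inputsize,\log(1/\varepsilon))$. It can be evaluated to
any number of bits in polynomial time.

Changing $t$ and the roots of the higher levels by at most $\Delta$ changes
$G^j_k-C^j_k$ by at most $\Lambda\Delta$, uniformly in $\theta$. The true
function has slope at least $\eta$ in absolute value. Bisection therefore
locates its root to within $3\Lambda\Delta/\eta$. Over all levels, errors
grow by a factor of at most $(3\Lambda/\eta)^{m+1}$, so polynomially many
bits suffice. The same induction, applied to
$|\theta_k|\leq|G_k^j(0)-C_k^j(0)|/\eta$, bounds the roots by $2^{\poly}$.
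It also shows that $G^{-1}$, and hence $M$, is $2^{\poly}$-Lipschitz in
$t$. By~\eqref{eq:size}, the two coordinates of $G^{-1}$ cross at a
parameter of size at most $2^{\poly}$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For a given $t$, bisect on $\theta$ until
$|G_1^{-1}-G_2^{-1}|\leq\delta/8$. Either coordinate is then within
$\delta/8$ of $M(t)$. Using Lemma~\ref{lem:bracket}, bisect on $t$ until
$|M(t)-2\delta|\leq\delta/2$. In both searches, an estimate either
certifies the stopping condition or determines the sign, and the Lipschitz
bounds limit the number of iterations to a polynomial. The final pair
$(t,\theta)$ satisfies the hypothesis of Lemma~\ref{lem:certificate}.

Approximate its cutoffs from above to within $\zeta=\delta/(m+2)$, keeping
them nondecreasing and at most one. Raising cutoffs only lowers bids, so it
creates no overbidding. It changes each bidder's bid on a set of measure at
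most $m\zeta$ and each winning probability by at most $\zeta$. The regret
is at most $6\delta+(m+2)\zeta=\varepsilon$. Appendix~\ref{sec:exact} gives
the exact statement for finite supports.
\end{proof}

\section{Open questions}

Our hard instances use geometrically spaced bids, which hold the anchors in
place. Are three bidders still hard when the bids are consecutive multiples
of one increment? They also use continuous priors to produce ramps. Is the
threshold again three when all supports are finite?

For two bidders with finite supports, our exact algorithm passes through a
high-precision approximation. Is there a strongly polynomial algorithm?

\paragraph{AI Use Statement.}
This paper was written by an AI system. Its proofs have not been checked by
computer or refereed.

\appendix
\section{Exact equilibria for two bidders with finite supports}
\label{sec:exact}

We use the standard rounding argument for piecewise linear problems; see,
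for example,~\cite{EY10}. For each value $v$ of bidder $i$ and each bid
$b_j\leq v$, let $y_i(v,j)$ be the probability of having value $v$ and
bidding $b_j$. With two bidders, $H_i(j)$ is linear in the rival's
variables. The constraints
\[
 y_i(v,j)\geq0,\qquad\sum_jy_i(v,j)=\Pr[v_i=v],\qquad0\leq U_i(v)\leq1,
\]
\[
 s_i(v,j):=U_i(v)-(v-b_j)H_i(j)\geq0
\]
therefore define a rational polytope. A point with $y_i(v,j)s_i(v,j)=0$
for every triple $(i,v,j)$ is an exact mixed equilibrium, since a bid above
one's value is never a profitable deviation.

An $\varepsilon$-equilibrium, with $U_i(v)$ set to the best attainable
utility, gives a point of this polytope at which every such product is at
most $\varepsilon$. For each triple select the smaller factor, which is at
most $\sqrt\varepsilon$. Minimize the sum of the selected affine functions
over the polytope. The optimum is attained at a vertex, so it is either
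zero or at least $2^{-\poly(\inputsize)}$, for a polynomial that does not
depend on the selection. A suitable $\varepsilon=2^{-\poly(\inputsize)}$
forces it to be zero. One linear program then returns an exact equilibrium.

\end{document}
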